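\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=30mm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SAut}{SAut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}

\begin{document}
\title{The Formanek--Procesi theorem for CAT(0) spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a finite index subgroup of $\Aut(F_n)$ with $n\geq 3$, or of $\Out(F_n)$ with $n\geq 4$. We prove that $\Gamma$ cannot act properly discontinuously by isometries on a CAT(0) space with the bounded packing property, even if parabolic isometries are allowed. In particular, $\Gamma$ is not the fundamental group of any complete manifold of bounded nonpositive curvature. The reason is that certain nonabelian free subgroups have sublinear displacement in every action on a CAT(0) space. As an application, we show that for $n\geq 4$ the group $\Aut(F_n)$ has a global fixed point on every complete CAT(0) space of dimension at most $n-2$.
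\end{abstract}

\maketitle

\section{Introduction}\label{intro}

In \cite{FP92}, Formanek and Procesi proved that the automorphism group $\Aut(F_n)$ of a free group of rank $n\geq 3$ has no faithful linear representation. The same then holds for $\Out(F_n)$ when $n\geq 4$. This is one of the basic differences between these groups and $\GL_n(\mathbb Z)$, which acts properly discontinuously on a symmetric space of nonpositive curvature.

Whether they can act properly on some other nonpositively curved space has been studied since the early 1990s. Gersten \cite{Ge94} showed that in the same range of $n$ they are not CAT(0) groups, and his argument excludes all proper actions by semisimple isometries. Bridson and Vogtmann \cite{BV95} treated $\Out(F_3)$. Bridson \cite{Br11} proved that for $n\geq 4$ the Nielsen automorphisms are elliptic in every semisimple action.

These obstructions disappear once parabolic isometries are allowed, because they only force Nielsen automorphisms to behave like elementary matrices. The Formanek--Procesi theorem does allow parabolics, but it applies only when the isometry group is linear. Groups acting properly on CAT(0) spaces can be very far from linear \cite{BM00}.

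A metric space has the \emph{bounded packing property} if for all $r>\delta>0$ there is $P(r,\delta)$ such that $P(r,\delta)$ balls of radius $\delta$ suffice to cover any ball of radius $r$. Examples are complete manifolds with a lower Ricci curvature bound, proper spaces with cocompact isometry group, and finite products of these. The results above leave the following question open.

\begin{question}\label{q-main}
Can a finite index subgroup of $\Aut(F_n)$ or $\Out(F_n)$ act properly discontinuously by isometries on a CAT(0) space with the bounded packing property, for instance on a Cartan--Hadamard manifold of bounded curvature?
\end{question}

This is the free group counterpart of Farb's conjecture that moduli space carries no complete finite-volume metric of bounded nonpositive curvature \cite{Fa06}. Note that Question \ref{q-main} restricts neither the volume nor the dimension. We answer it negatively in the whole range of the Formanek--Procesi theorem.

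\begin{theorem}\label{main}
Let $\Gamma$ be a finite index subgroup of $\Aut(F_n)$ with $n\geq 3$, or of $\Out(F_n)$ with $n\geq 4$. For every isometric action of $\Gamma$ on a CAT(0) space $X$ and every $x\in X$,
\[
\lim_{R\to\infty}\frac1R\log\#\{\gamma\in\Gamma: d(x,\gamma x)\leq R\}=\infty .
\]
In particular, $\Gamma$ does not act properly discontinuously by isometries on any CAT(0) space with the bounded packing property.
\end{theorem}

\begin{remark}
\begin{enumerate}
\item[(a)] It follows that $\Gamma$ is not the fundamental group of any complete Riemannian manifold or orbifold with sectional curvature in $[-1,0]$. The first assertion of Theorem \ref{main} needs no local compactness or finite dimensionality.
\item[(b)] The group $\Aut(F_2)$ is a CAT(0) group \cite{PRW10}, so Question \ref{q-main} is now settled for $\Aut(F_n)$ for every $n$. Since $\Out(F_2)=\GL_2(\mathbb Z)$, the only case left is $\Out(F_3)$. We do not decide that case. Nor do we decide whether there are proper actions with superexponential orbit growth.
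\end{enumerate}
\end{remark}

Like the linear theorem, Theorem \ref{main} comes from a restriction on all actions, faithful or not. We write $\iota(w)$ for conjugation by $w\in F_n$.

\begin{theorem}\label{structure}
Let $n\geq 3$, and let a finite index subgroup $\Gamma$ of $\Aut(F_n)$ act by isometries on a CAT(0) space $X$. Let $A$ be a proper free factor of $F_n$, and let $H$ be a finitely generated subgroup of $\Gamma\cap\iota(A)$. If $n=3$, assume that $H\subset\iota([A,A])$. Then:
\begin{enumerate}
\item $d(x,hx)=o(|h|_S)$ for $h\in H$, where $|\cdot|_S$ is a word norm on $H$;
\item if $X$ is finite-dimensional or has the bounded packing property, then $H$ has almost fixed points;
\item if $X$ has the bounded packing property and the image of $\Gamma$ acts properly discontinuously, then the image of $H$ is almost nilpotent.
\end{enumerate}
\end{theorem}

\noindent The strategy comes from the proof by Ji and Wu of the Tits alternative for visibility spaces \cite{JW25}, which builds on \cite{JW24}. They show that a group with a single limit point has sublinear displacement, by an argument inspired by Karlsson and Margulis \cite{KM99}. Bounded packing turns this into subexponential growth. Iterated transverse spaces then produce almost fixed points, and the Margulis lemma of Breuillard, Green and Tao \cite{BGT12} gives almost nilpotency.

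In their work the sublinearity is supplied by the visibility axiom. Our new step, Proposition \ref{key}, shows that it can be forced by a relation in the group, with no assumption on the CAT(0) space. The relation is the one used by Formanek and Procesi: there are commuting homomorphisms $\alpha,\beta$ from a free group such that the product $\alpha\beta$ is conjugate to $\beta$. If the space split as a product, as in Monod's theorem \cite{Mo06}, the theorem of Pythagoras would force $\alpha$ to have zero speed. Such a splitting need not exist, and we use instead a ray that tracks an orbit of $\beta$.
\\

The same estimate bears on another problem, studied by Bridson \cite{Br25}.

\begin{question}\label{q-fix}
What is the least dimension of a CAT(0) space on which $\Aut(F_n)$ acts by isometries without a global fixed point?
\end{question}

The action through $\GL_n(\mathbb Z)$ shows that the answer is at most $n(n+1)/2-1$. Let $\SAut(F_n)$ be the preimage of $\SL_n(\mathbb Z)$ in $\Aut(F_n)$. We obtain the following lower bound, which we do not claim to be sharp.

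\begin{theorem}\label{fixed}
Let $n\geq 4$. Every isometric action of $\SAut(F_n)$, $\Aut(F_n)$ or $\Out(F_n)$ on a CAT(0) space of dimension at most $n-2$ has a global fixed point.
\end{theorem}

The best previous result known to us is Bridson's \cite{Br25}, which covers dimensions up to about $2n/3$. See also Varghese \cite{Va14}, and Chen, Zhang and Zhao \cite{CZZ26} for free products. The bound $n-2$ is the one that Farb \cite{Fa09} obtained from Helly's theorem for semisimple actions of $\SL_n(\mathbb Z)$. His conjecture on general higher rank lattices was recently proved in \cite{BBBS26}. Farb's argument uses the nilpotency of the triangular subgroups of $\SL_n(\mathbb Z)$. The triangular subgroups of $\Aut(F_n)$ contain nonabelian free groups, and sublinear displacement takes the place of nilpotency.

\subsection*{Plan of the paper}
Section \ref{prelim} collects background material. In Section \ref{sec-sub} we prove the sublinear estimate. In Section \ref{sec-almost} we use transverse spaces to find almost fixed points. Theorems \ref{main}, \ref{structure} and \ref{fixed} are proved in Section \ref{sec-proofs}.

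\section{Preliminaries}\label{prelim}

All CAT(0) spaces in this paper are complete, and all actions are by isometries. Our general reference is \cite{BH99}.

\subsection*{CAT(0) spaces}\hfill

The \emph{translation length} of an isometry $g$ of a CAT(0) space $X$ is
\[
|g|=\inf_{x\in X}d(x,gx)=\lim_{k\to\infty}\frac{d(x,g^kx)}{k}.
\]
It is invariant under conjugation.

\begin{lemma}\label{quadratic}
On an abelian group of isometries of $X$, the function $g\mapsto|g|^2$ is a positive semidefinite quadratic form.
\end{lemma}

\begin{proof}
In a CAT(0) quadrilateral, the sum of the squares of the diagonals is at most the sum of the squares of the sides. Apply this to $x,\,g^kx,\,g^kh^kx,\,h^kx$ and let $k\to\infty$. We get
\[
|gh|^2+|gh^{-1}|^2\leq 2|g|^2+2|h|^2 .
\]
Replacing $(g,h)$ by $(gh,gh^{-1})$ gives the reverse inequality. So the parallelogram law holds.
\end{proof}

\begin{definition}
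Let $H$ be a group with a finite generating set $S$, acting on $X$. We say that $H$ \emph{acts sublinearly} if
\[
\lim_{k\to\infty}\frac{\max_{|h|_S\leq k}d(x,hx)}{k}=0,
\]
and that $H$ has \emph{almost fixed points} if $\inf_{y\in X}\max_{s\in S}d(y,sy)=0$.
\end{definition}

Neither property depends on $S$ or $x$. Both pass to finitely generated subgroups, and to the target of an equivariant Lipschitz map. Either one implies that $|h|=0$ for all $h\in H$.

\begin{lemma}\label{growth}
Suppose that $X$ has the bounded packing property and that $\Gamma$ acts on it properly discontinuously. Then there are $K$ and $P$ such that
\[
\#\{\gamma\in\Gamma: d(x,\gamma x)\leq R\}\leq KP^R\quad\text{for all }R>0.
\]
\end{lemma}

\begin{proof}
Let $P=P(2,1)$. Since $X$ is geodesic, induction on $k$ shows that a ball of radius $k+1$ is covered by $P^k$ unit balls. The space $X$ is proper, so $K=\#\{\gamma: d(x,\gamma x)\leq 2\}$ is finite. Each unit ball contains $\gamma x$ for at most $K$ elements $\gamma$.
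\end{proof}

\subsection*{Dimension}\hfill

By $\dim X$ we mean Kleiner's geometric dimension, which is the supremum of the topological dimensions of the compact subsets of $X$. We have $H_k(U,V)=0$ for every open pair $(U,V)$ in $X$ and every $k>\dim X$ \cite[Theorem A]{Kl99}. An ultralimit of rescaled copies of $X$ has dimension at most $\dim X$; this follows from \cite[Theorem 1.3]{CL10}.

\begin{lemma}\label{nerve}
If the nerve of a finite family of open convex subsets of $X$ is a $k$-sphere, then $\dim X>k$.
\end{lemma}

\begin{proof}
The union $U$ of the family is homotopy equivalent to the nerve. Since $X$ is contractible, $H_{k+1}(X,U)\cong\widetilde H_k(U)\neq 0$.
\end{proof}

The next result is due to Caprace and Lytchak, combined with the existence of canonical circumcenters proved by Balser and Lytchak. We write $X(\infty)$ for the geometric boundary.

\begin{theorem}[{\cite[Theorem 1.1]{CL10}, \cite[Proposition 1.4]{BL05}}]\label{CL}
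Let $X$ be finite-dimensional, and let $(C_\varepsilon)_{\varepsilon>0}$ be a nested family of nonempty closed convex subsets with empty intersection. Then $\Sigma=\bigcap_\varepsilon C_\varepsilon(\infty)$ contains a point that is fixed by every isometry of $X$ preserving $\Sigma$.
\end{theorem}

\subsection*{Busemann functions}\hfill

Let $c$ be a unit speed ray from $x$ to $\xi\in X(\infty)$, with Busemann function $B(y)=\lim_{s\to\infty}(d(y,c(s))-s)$. If an isometry $g$ fixes $\xi$, then $\chi_\xi(g)=B(gy)-B(y)$ does not depend on $y$. This defines a homomorphism from the stabilizer of $\xi$ to $\mathbb R$, and
\begin{equation}\label{char}
|\chi_\xi(g)|\leq|g|.
\end{equation}

\begin{lemma}\label{busemann}
For all $y\in X$ and $t\geq 0$,
\[
d(y,c(t))^2\leq d(x,y)^2+2tB(y)+t^2 .
\]
\end{lemma}

\begin{proof}
For $s>t$, the CAT(0) inequality gives
\[
d(y,c(t))^2\leq\Big(1-\frac ts\Big)d(y,x)^2+\frac ts\,d(y,c(s))^2-t(s-t).
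\]
Substitute $d(y,c(s))=s+B(y)+o(1)$ and let $s\to\infty$.
\end{proof}

\subsection*{Transverse spaces}\hfill

For $y\in X$, let $c_y$ be the ray from $y$ to $\xi$, parametrized so that $B(c_y(t))=-t$. Set
\[
d_\xi(y,y')=\lim_{t\to\infty}d(c_y(t),c_{y'}(t)).
\]
The \emph{transverse space} $X_\xi$ is the completed metric quotient of $(X,d_\xi)$. The stabilizer of $\xi$ acts on it, and the natural map $X\to X_\xi$ is equivariant and $1$-Lipschitz with dense image.

\begin{theorem}[{see \cite[\S3]{CM13} and \cite[\S2]{HIJKW26}}]\label{transverse}
The space $X_\xi$ is CAT(0), and $X_\xi\times\mathbb R$ embeds isometrically in an ultralimit of $X$. If $X$ is finite-dimensional, then $\dim X_\xi<\dim X$. If $X$ has the bounded packing property, then so does $X_\xi$. In either case there is no infinite sequence $X,\,X_{\xi_1},\,(X_{\xi_1})_{\xi_2},\dots$ of iterated transverse spaces.
\end{theorem}

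\begin{lemma}\label{lift}
Suppose that a finitely generated group $H$ fixes $\xi$ and that $\chi_\xi(H)=0$. If $H$ has almost fixed points in $X_\xi$, then it has almost fixed points in $X$.
\end{lemma}

\begin{proof}
Given $\varepsilon>0$, density gives $y\in X$ with $d_\xi(y,sy)<\varepsilon$ for every generator $s$. Since $s$ preserves $B$, we have $sc_y(t)=c_{sy}(t)$. So each generator moves $c_y(t)$ by less than $\varepsilon$ once $t$ is large.
\end{proof}

\subsection*{Automorphisms of free groups}\hfill

We compose automorphisms from right to left. Fix a basis $x_1,\dots,x_n$ of $F_n$, and let $A_J=\langle x_j: j\in J\rangle$. For $i\notin J$ and $w\in A_J$, define
\[
\rho_i(w):x_i\mapsto x_iw,\qquad \lambda_i(w):x_i\mapsto w^{-1}x_i,
\]
where the other basis elements are fixed. Then $\rho_i$ and $\lambda_i$ are homomorphisms $A_J\to\SAut(F_n)$ with commuting images. Replacing $x_i$ by $x_i^{-1}$ in the basis interchanges them. The \emph{Nielsen automorphisms} $\rho_i(x_j)$ and $\lambda_i(x_j)$ generate $\SAut(F_n)$ \cite{Ge84}.

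We need two identities. On $A=\langle x_1,\dots,x_{n-1}\rangle$, the homomorphisms $\iota$ and $\rho_n$ have commuting images, and
\begin{equation}\label{rel1}
\iota(x_n)^{-1}\rho_n(w)\,\iota(x_n)=\iota(w)\rho_n(w)\qquad(w\in A).
\end{equation}
Both facts follow from $\varphi\,\iota(g)\varphi^{-1}=\iota(\varphi(g))$. If $i\neq j$ and $i,j\notin J$, then $\rho_i(A_J)$ commutes with $\rho_j(A_J)$, and
\begin{equation}\label{rel2}
\rho_i(x_j)^{-1}\rho_j(w)\,\rho_i(x_j)=\rho_i(w)\rho_j(w)\qquad(w\in A_J).
\end{equation}
Indeed, $\rho_j(w)\rho_i(x_j)$ and $\rho_i(x_j)\rho_i(w)\rho_j(w)$ both send $x_i$ to $x_ix_jw$ and $x_j$ to $x_jw$.

\section{Sublinear displacement}\label{sec-sub}

Throughout this section $X$ is an arbitrary CAT(0) space and $x\in X$.

Let $H$ be a group with a finite symmetric generating set $S$ containing the identity. Let $T$ be the shift on $\Omega=S^{\mathbb N}$. For $\omega=(s_1,s_2,\dots)$, put $w_k=w_k(\omega)=s_1\cdots s_k$. Suppose that $H$ acts on $X$ and that $\mu$ is an ergodic $T$-invariant probability measure. By Kingman's theorem, $d(x,w_kx)/k$ converges $\mu$-almost surely to a constant, which we call the \emph{$\mu$-speed} of the action.

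The following is a case of the semi-uniform subadditive ergodic theorem \cite{Sc98}. We recall the short proof.

\begin{lemma}\label{uniform}
If the $\mu$-speed vanishes for every ergodic $\mu$, then $H$ acts sublinearly.
\end{lemma}

\begin{proof}
The functions $f_k(\omega)=d(x,w_kx)$ are continuous and nonnegative, and $f_{k+l}\leq f_k+f_l\circ T^k$. Let $f_k$ attain its maximum at $\omega_k$, and put $L=\lim f_k(\omega_k)/k$. Cut a word into blocks of length $m$ and average over the $m$ possible offsets. This gives
\[
f_k\leq\frac1m\sum_{j<k}f_m\circ T^j+2m\max f_1 .
\]
Let $\nu$ be a weak limit point of the measures $\frac1k\sum_{j<k}\delta_{T^j\omega_k}$. It is $T$-invariant, and $\frac1m\int f_m\,d\nu\geq L$ for every $m$. By Kingman's theorem, some ergodic component of $\nu$ has speed at least $L$. Hence $L=0$.
\end{proof}

\begin{theorem}[{Karlsson--Margulis \cite[Theorem 2.1]{KM99}}]\label{KM}
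If the $\mu$-speed $b$ is positive, then for $\mu$-almost every $\omega$ there is a unit speed ray $c$ from $x$ with $d(w_kx,c(bk))=o(k)$.
\end{theorem}

We can now prove the main estimate of the paper.

\begin{proposition}\label{key}
Let $A$ be a group, and let $\alpha,\beta:A\to\Isom(X)$ be homomorphisms with commuting images. Suppose that there is $t\in\Isom(X)$ with
\[
t^{-1}\beta(w)\,t=\alpha(w)\beta(w)\quad\text{for all }w\in A.
\]
Let $A_0$ be the subgroup generated by $[A,A]$ and the elements $w$ with $|\alpha(w)|=0$. Then every finitely generated subgroup $H$ of $A_0$ acts sublinearly through $\alpha$.
\end{proposition}

\begin{proof}
Let $\mu$ be an ergodic measure on $\Omega$. Let $a$ and $b$ be the $\mu$-speeds of the actions of $H$ through $\alpha$ and $\beta$. By Lemma \ref{uniform}, it suffices to show that $a=0$.

Fix a $\mu$-typical $\omega$, and set
\[
p_k=\beta(w_k)x,\qquad q_k=\alpha(w_k)\beta(w_k)x .
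\]
Since $\alpha(w_k)$ commutes with $\beta(w_k)$,
\begin{equation}\label{e1}
d(p_k,q_k)=d(x,\alpha(w_k)x)=ak+o(k).
\end{equation}
Since $q_k=t^{-1}\beta(w_k)tx$,
\begin{equation}\label{e2}
d(x,q_k)\leq d(x,p_k)+2d(x,tx)=bk+o(k).
\end{equation}
There are two cases.

\emph{Case (1).} If $b=0$, then $p_k$ and $q_k$ are both within $o(k)$ of $x$. So $a=0$ by \eqref{e1}.

\emph{Case (2).} If $b>0$, Theorem \ref{KM} gives a ray $c$ from $x$ with
\begin{equation}\label{e3}
d(p_k,c(bk))=o(k).
\end{equation}
Let $\xi=c(\infty)$, and let $B$ be the Busemann function of $c$.

For any $v\in A$, the isometry $\alpha(v)$ moves every $p_k$ by the same distance $d(x,\alpha(v)x)$. By \eqref{e3}, the convex function $s\mapsto d(c(s),\alpha(v)c(s))$ is $o(s)$, and so it is bounded. Thus all of $\alpha(A)$ fixes $\xi$.

The homomorphism $\chi_\xi\circ\alpha:A\to\mathbb R$ vanishes on $[A,A]$. By \eqref{char}, it also vanishes on the elements $w$ with $|\alpha(w)|=0$. Hence it vanishes on $H$. As $q_k=\alpha(w_k)p_k$, we obtain
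\[
B(q_k)=B(p_k)=-bk+o(k).
\]
Lemma \ref{busemann} and \eqref{e2} now give
\[
d(q_k,c(bk))^2\leq b^2k^2-2b^2k^2+b^2k^2+o(k^2)=o(k^2).
\]
Together with \eqref{e3}, this shows that $d(p_k,q_k)=o(k)$. So $a=0$ by \eqref{e1}.
\end{proof}

To identify $A_0$ in our applications we need the next lemma. For semisimple actions it is due to Bridson \cite{Br11}.

\begin{lemma}\label{nielsen}
Let $n\geq 4$, and let $\SAut(F_n)$ act on $X$. Then every Nielsen automorphism, and every $\iota(x_j)$, has translation length zero.
\end{lemma}

\begin{proof}
The automorphisms $u_i=\rho_i(x_1)$, $i=2,3,4$, commute with each other. By \eqref{rel2}, for $i\neq j$ the product $u_iu_j$ is conjugate both to $u_i$ and to $u_j$. Since $\rho_2(x_4)$ commutes with $u_3$, the same identity shows that $u_2u_3u_4$ is conjugate to $u_3u_4$. So these seven elements have the same translation length $\ell$. By Lemma \ref{quadratic},
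\[
\ell^2=|u_2u_3u_4|^2=\sum_{i<j}|u_iu_j|^2-\sum_i|u_i|^2=0 .
\]
The basis is arbitrary, so this covers all $\rho_i(x_j)$ and $\lambda_i(x_j)$. Finally, $\iota(x_j)^{-1}$ is the product of the commuting elements $\lambda_i(x_j)$ and $\rho_i(x_j)$, $i\neq j$. Its translation length is therefore zero as well.
\end{proof}

\begin{corollary}\label{sublinear}
Let $n\geq 3$, let $\SAut(F_n)$ act on $X$, and put $A=\langle x_1,\dots,x_{n-1}\rangle$.
\begin{enumerate}
\item Every finitely generated subgroup of $\iota([A,A])$ acts sublinearly.
\item If $n\geq 4$, then $\iota(A)$ acts sublinearly.
\item If $n\geq 4$, $i\notin J$ and $|J|\leq n-2$, then $\rho_i(A_J)$ and $\lambda_i(A_J)$ act sublinearly.
\end{enumerate}
\end{corollary}

\begin{proof}
For (1) and (2), apply Proposition \ref{key} to $\alpha=\iota$ and $\beta=\rho_n$, using \eqref{rel1}. When $n\geq 4$, Lemma \ref{nielsen} shows that $A_0=A$.

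For (3), choose $j\notin J\cup\{i\}$. Apply Proposition \ref{key} to the group $A_J$ with $\alpha=\rho_i$ and $\beta=\rho_j$, using \eqref{rel2}. Again Lemma \ref{nielsen} shows that $A_0$ is the whole group. The case of $\lambda_i$ follows by replacing $x_i$ with $x_i^{-1}$.
\end{proof}

\section{Almost fixed points}\label{sec-almost}

In \cite{JW25}, sublinearity and properness give amenability, and the theorem of Adams and Ballmann \cite{AB98} is then applied in successive transverse spaces. Our actions need not be proper. Following Hou, Izeki, Ji, Karlsson and Wu \cite{HIJKW26}, we use a theorem of Izeki in place of amenability.

\begin{theorem}[{\cite[Theorem A]{Iz23}}]\label{Izeki}
Let $X$ be a CAT(0) space that is proper or finite-dimensional, and let $H$ be a finitely generated group acting on $X$. Suppose that the simple random walk $(w_k)$ for some finite symmetric generating set satisfies $\mathbb E\,d(x,w_kx)=o(k)$. Then $H$ fixes a point of $X(\infty)$ or preserves a flat in $X$.
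\end{theorem}

\begin{proposition}[{\cite[Proposition 9.3]{BF21}}]\label{BF}
A finitely generated group that acts sublinearly on a Euclidean space $\mathbb R^m$ has a global fixed point.
\end{proposition}

\begin{proposition}\label{almost}
Let $X$ be a CAT(0) space that is finite-dimensional or has the bounded packing property. If a finitely generated group $H$ acts sublinearly on $X$, then it has almost fixed points.
\end{proposition}

\begin{proof}
Suppose that it has none. By Proposition \ref{BF}, $H$ preserves no flat. So it fixes a point $\xi\in X(\infty)$ by Theorem \ref{Izeki}. All elements of $H$ have translation length zero, so $\chi_\xi(H)=0$.

The action on $X_\xi$ is sublinear, and by Lemma \ref{lift} it has no almost fixed points. By Theorem \ref{transverse}, the space $X_\xi$ satisfies the same hypothesis as $X$. Repeating the argument yields an infinite sequence of iterated transverse spaces. This contradicts Theorem \ref{transverse}.
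\end{proof}

For Theorem \ref{fixed} we also need to combine subgroups that have almost fixed points.

\begin{lemma}\label{extension}
Let $G$ act on a finite-dimensional CAT(0) space $X$. Suppose that $G=HK$, where $H$ and $K$ are finitely generated subgroups and $H$ is normal. If $H$ and $K$ have almost fixed points, then so does $G$.
\end{lemma}

\begin{proof}
We argue by induction on $\dim X$. There is nothing to prove when $X$ is a point.

Suppose first that $H$ has a fixed point. Its fixed set $Y$ is closed, convex and $G$-invariant. The nearest point projection to $Y$ is equivariant and $1$-Lipschitz. So $K$ has almost fixed points in $Y$, and therefore so does $G$.

Suppose now that $H$ has no fixed point. Let $S$ be a finite generating set of $H$. The closed convex sets
\[
C_\varepsilon=\{y\in X: d(y,sy)\leq\varepsilon\text{ for all }s\in S\},\qquad\varepsilon>0,
\]
are nonempty and have empty intersection. Given $g\in G$, let $L\geq 1$ bound the word norms of the elements $gsg^{-1}\in H$, $s\in S$. Then $C_{\varepsilon/L}\subset gC_\varepsilon$ for every $\varepsilon$. Hence $\bigcap_\varepsilon C_\varepsilon(\infty)$ is $G$-invariant, and $G$ fixes a point $\xi\in X(\infty)$ by Theorem \ref{CL}.

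By \eqref{char}, $\chi_\xi$ vanishes on $H$ and on $K$, hence on $G$. Both $H$ and $K$ have almost fixed points in $X_\xi$, and $\dim X_\xi<\dim X$. By induction, $G$ has almost fixed points in $X_\xi$. Lemma \ref{lift} completes the proof.
\end{proof}

The last lemma of this section is a well-known rescaling argument, which goes back to Gromov.

\begin{lemma}\label{rescale}
Suppose that a finitely generated group acts on a CAT(0) space $X$ without a global fixed point. Then it acts without almost fixed points on a CAT(0) space of dimension at most $\dim X$.
\end{lemma}

\begin{proof}
Let $D(y)=\max_{s\in S}d(y,sy)>0$, where $S$ is a finite generating set. We claim that for each $k$ there is $y_k\in X$ such that $D\geq D(y_k)/2$ on the ball of radius $kD(y_k)$ about $y_k$. Otherwise, from any point $y$ we could move a distance at most $kD(y)$ and halve the value of $D$. Repeating this gives a Cauchy sequence whose limit is a fixed point.

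The group acts on the ultralimit of the pointed spaces $(X,d/D(y_k),y_k)$. There, every point is moved at least $1/2$ by some element of $S$.
\end{proof}

\section{Almost nilpotency and global fixed points}\label{sec-proofs}

We recall the generalized Margulis lemma of Breuillard, Green and Tao.

\begin{theorem}[{\cite[Corollary 11.17]{BGT12}}]\label{BGT}
For every $P$ there is $\varepsilon>0$ with the following property. Let $X$ be a metric space in which each ball of radius $4$ is covered by $P$ unit balls, and let $G$ be a group of isometries acting properly discontinuously on $X$. Then for each $y\in X$, the subgroup generated by $\{g\in G: d(y,gy)\leq\varepsilon\}$ is almost nilpotent.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{structure}]
Choose a basis with $A\subset\langle x_1,\dots,x_{n-1}\rangle$. Consider
\[
Y=\{f:\Aut(F_n)\to X\ :\ f(\gamma g)=\gamma f(g)\text{ for all }\gamma\in\Gamma\}.
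\]
This is a product of $[\Aut(F_n):\Gamma]$ copies of $X$, so it is a CAT(0) space. The whole group $\Aut(F_n)$ acts on it by $(hf)(g)=f(gh)$. By Corollary \ref{sublinear}, $H$ acts sublinearly on $Y$. The map $Y\to X$, $f\mapsto f(1)$, is $1$-Lipschitz and $\Gamma$-equivariant. So $H$ acts sublinearly on $X$, which is Part (1).

Part (2) follows from Proposition \ref{almost}. For Part (3), choose a point that each generator of $H$ moves by at most the constant $\varepsilon$ of Theorem \ref{BGT}. Applying that theorem to the image of $\Gamma$ shows that the image of $H$ is almost nilpotent.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Extending automorphisms by $x_n\mapsto x_n$ embeds $\Aut(F_{n-1})$ in $\Out(F_n)$. It therefore suffices to treat a finite index subgroup $\Gamma$ of $\Aut(F_n)$ with $n\geq 3$.

Let $A=\langle x_1,x_2\rangle$. The group $\Gamma\cap\iota([A,A])$ has finite index in a nonabelian free group, so it contains a free subgroup $H$ of rank $2$. The ball of radius $k$ in $H$ has at least $3^k$ elements. Let $\varepsilon>0$. By Theorem \ref{structure}(1), when $k$ is large each of these elements moves $x$ by at most $\varepsilon k$. Hence
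\[
\liminf_{R\to\infty}\frac1R\log\#\{\gamma\in\Gamma: d(x,\gamma x)\leq R\}\geq\frac{\log 3}{\varepsilon}.
\]
As $\varepsilon$ is arbitrary, the first assertion follows. The second follows from the first and Lemma \ref{growth}.
\end{proof}

It remains to prove Theorem \ref{fixed}. Step 1 below is a form of Bridson's bootstrapping argument \cite{Br25}, and Step 3 follows Farb \cite{Fa09}.

\begin{proof}[Proof of Theorem \ref{fixed}]
If $\SAut(F_n)$ has a fixed point, then $\Aut(F_n)$ has a bounded orbit and hence a fixed point. The group $\Out(F_n)$ is a quotient of $\Aut(F_n)$. So we may consider $\SAut(F_n)$ alone. By Lemma \ref{rescale}, it suffices to show that it has almost fixed points whenever it acts on a CAT(0) space $X$ with $\dim X\leq n-2$.

For a finite set $E$ of automorphisms and $\varepsilon>0$, write
\[
U_\varepsilon(E)=\{y\in X: d(y,gy)<\varepsilon\text{ for all }g\in E\}.
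\]
This set is open and convex.

\emph{Step 1. For every $i\notin J$, the groups $\rho_i(A_J)$ and $\lambda_i(A_J)$ have almost fixed points.}

For $|J|\leq n-2$, this follows from Corollary \ref{sublinear}(3) and Proposition \ref{almost}. Let $|J|=n-1$. The two groups are conjugate in $\SAut(F_n)$, by the automorphism that inverts $x_i$ and one other basis element. So if the claim fails, it fails for both.

Assume that it fails, and consider the $2(n-1)$ sets
\[
U_\varepsilon(\{\rho_i(x_j)\}),\qquad U_\varepsilon(\{\lambda_i(x_j)\}),\qquad j\in J.
\]
For small $\varepsilon$, the $n-1$ sets of the first kind have empty intersection, and so do those of the second kind. On the other hand, let $J',J''$ be proper subsets of $J$. The commuting groups $\rho_i(A_{J'})$ and $\lambda_i(A_{J''})$ have almost fixed points, so their product does too, by Lemma \ref{extension}.

Thus a subfamily has a common point exactly when it omits at least one set of each kind. The nerve is the join $S^{n-3}*S^{n-3}=S^{2n-5}$. Lemma \ref{nerve} gives $\dim X\geq 2n-4>n-2$, a contradiction.

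\emph{Step 2. Triangular subgroups have almost fixed points.}

For $2\leq i\leq n$, put
\[
M_i=\rho_i(A_{\{1,\dots,i-1\}})\,\lambda_i(A_{\{1,\dots,i-1\}}),\qquad T_i=\langle M_2,\dots,M_i\rangle .
\]
By Step 1 and Lemma \ref{extension}, each $M_i$ has almost fixed points. Every $\varphi\in T_{i-1}$ preserves $A_{\{1,\dots,i-1\}}$ and fixes $x_i,\dots,x_n$. Hence $\varphi\rho_i(w)\varphi^{-1}=\rho_i(\varphi(w))$, and likewise for $\lambda_i$. So $M_i$ is normal in $T_i=M_iT_{i-1}$. By Lemma \ref{extension} and induction on $i$, the group $T_n$ has almost fixed points. This holds for every ordering of the basis.

\emph{Step 3. The whole group has almost fixed points.}

With indices taken modulo $n$, let $E_i=\{\rho_i(x_{i-1}),\lambda_i(x_{i-1})\}$. By \eqref{rel2},
\[
\rho_i(x_k)\in\langle\rho_i(x_{i-1}),\rho_{i-1}(x_k)\rangle\quad\text{for }k\neq i,\,i-1,
\]
and the same holds for $\lambda$. By induction on the cyclic distance from $k$ to $i$, the group generated by $E_1,\dots,E_n$ contains all Nielsen automorphisms. So it is $\SAut(F_n)$.

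Any $n-1$ of the sets $E_i$ lie in the group $T_n$ for a cyclic reordering of the basis. By Step 2, any $n-1$ of the sets $U_\varepsilon(E_i)$ have a common point. If $\SAut(F_n)$ had no almost fixed points, then for small $\varepsilon$ all $n$ of them would have empty intersection. Their nerve would be $S^{n-2}$, and Lemma \ref{nerve} would give $\dim X>n-2$. This contradiction proves the theorem.
\end{proof}

\begin{thebibliography}{HIJKW26}

\bibitem[AB98]{AB98} S. Adams and W. Ballmann, \emph{Amenable isometry groups of Hadamard spaces}, Math. Ann. \textbf{312} (1998).

\bibitem[BBBS26]{BBBS26} Saar Bader, Shaked Bader, U. Bader and R. Sauer, \emph{Fixed point properties and cohomology of Banach representations of arithmetic groups}, arXiv:2609.24951.

\bibitem[BL05]{BL05} A. Balser and A. Lytchak, \emph{Centers of convex subsets of buildings}, Ann. Global Anal. Geom. \textbf{28} (2005).

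\bibitem[BF21]{BF21} E. Breuillard and K. Fujiwara, \emph{On the joint spectral radius for isometries of non-positively curved spaces and uniform growth}, Ann. Inst. Fourier \textbf{71} (2021).

\bibitem[BGT12]{BGT12} E. Breuillard, B. Green and T. Tao, \emph{The structure of approximate groups}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{116} (2012).

\bibitem[Br11]{Br11} M. R. Bridson, \emph{The rhombic dodecahedron and semisimple actions of $\Aut(F_n)$ on CAT(0) spaces}, Fund. Math. \textbf{214} (2011).

\bibitem[Br25]{Br25} M. R. Bridson, \emph{Helly-type theorems, CAT(0) spaces, and actions of automorphism groups of free groups}, arXiv:2505.00943.

\bibitem[BH99]{BH99} M. R. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[BV95]{BV95} M. R. Bridson and K. Vogtmann, \emph{On the geometry of the automorphism group of a free group}, Bull. London Math. Soc. \textbf{27} (1995).

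\bibitem[BM00]{BM00} M. Burger and S. Mozes, \emph{Lattices in product of trees}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{92} (2000).

\bibitem[CL10]{CL10} P.-E. Caprace and A. Lytchak, \emph{At infinity of finite-dimensional CAT(0) spaces}, Math. Ann. \textbf{346} (2010).

\bibitem[CM13]{CM13} P.-E. Caprace and N. Monod, \emph{Fixed points and amenability in non-positive curvature}, Math. Ann. \textbf{356} (2013).

\bibitem[CZZ26]{CZZ26} Q. Chen, Q. Zhang and D. Zhao, \emph{Fixed points for actions of automorphism groups of free products on CAT(0) spaces}, arXiv:2611.33876.

\bibitem[Fa06]{Fa06} B. Farb, \emph{Some problems on mapping class groups and moduli space}, Proc. Sympos. Pure Math. \textbf{74}, Amer. Math. Soc., 2006.

\bibitem[Fa09]{Fa09} B. Farb, \emph{Group actions and Helly's theorem}, Adv. Math. \textbf{222} (2009).

\bibitem[FP92]{FP92} E. Formanek and C. Procesi, \emph{The automorphism group of a free group is not linear}, J. Algebra \textbf{149} (1992).

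\bibitem[Ge84]{Ge84} S. M. Gersten, \emph{A presentation for the special automorphism group of a free group}, J. Pure Appl. Algebra \textbf{33} (1984).

\bibitem[Ge94]{Ge94} S. M. Gersten, \emph{The automorphism group of a free group is not a CAT(0) group}, Proc. Amer. Math. Soc. \textbf{121} (1994).

\bibitem[HIJKW26]{HIJKW26} J. Hou, H. Izeki, R. Ji, A. Karlsson and Y. Wu, \emph{Torsion subgroups and fixed-point rigidity in CAT(0) geometry}, arXiv:2603.26158.

\bibitem[Iz23]{Iz23} H. Izeki, \emph{Isometric group actions with vanishing rate of escape on CAT(0) spaces}, Geom. Funct. Anal. \textbf{33} (2023).

\bibitem[JW24]{JW24} R. Ji and Y. Wu, \emph{On ends of finite-volume noncompact manifolds of nonpositive curvature}, Invent. Math. \textbf{237} (2024).

\bibitem[JW25]{JW25} R. Ji and Y. Wu, \emph{The Tits alternative for visibility spaces}, arXiv preprint, October 2025.

\bibitem[KM99]{KM99} A. Karlsson and G. A. Margulis, \emph{A multiplicative ergodic theorem and nonpositively curved spaces}, Comm. Math. Phys. \textbf{208} (1999).

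\bibitem[Kl99]{Kl99} B. Kleiner, \emph{The local structure of length spaces with curvature bounded above}, Math. Z. \textbf{231} (1999).

\bibitem[Mo06]{Mo06} N. Monod, \emph{Superrigidity for irreducible lattices and geometric splitting}, J. Amer. Math. Soc. \textbf{19} (2006).

\bibitem[PRW10]{PRW10} A. Piggott, K. Ruane and G. S. Walsh, \emph{The automorphism group of the free group of rank $2$ is a CAT(0) group}, Michigan Math. J. \textbf{59} (2010).

\bibitem[Sc98]{Sc98} S. J. Schreiber, \emph{On growth rates of subadditive functions for semiflows}, J. Differential Equations \textbf{148} (1998).

\bibitem[Va14]{Va14} O. Varghese, \emph{Fixed points for actions of $\Aut(F_n)$ on CAT(0) spaces}, M\"unster J. Math. \textbf{7} (2014).

\end{thebibliography}
\end{document}
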